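\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Real-analytic taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haefliger discovered that real-analytic foliations of codimension one are far more constrained than smooth ones. We show that on 3-manifolds they are nevertheless abundant. If every minimal set of a transversely oriented $C^{\infty,0}$ foliation of a closed oriented 3-manifold contains a leaf with nonabelian fundamental group, then its plane field is homotopic to that of a real-analytic taut foliation. Any finite set of compact leaves can be kept.

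It follows that every closed hyperbolic 3-manifold with positive first Betti number has a real-analytic taut foliation, and that every norm-minimizing surface in it is isotopic to a union of leaves of one. It also follows that the fully marked surface theorem holds in the analytic category. This disproves the conjecture of Gabai and Yazdi that the theorem fails in class $C^2$.
\end{abstract}

\maketitle

\section{Introduction}

Haefliger \cite{Hae58} proved that a closed manifold with finite fundamental group has no real-analytic foliation of codimension one. Every closed 3-manifold has a smooth one, so the existence problem depends on the regularity. Analytic examples can be obtained from closed 1-forms, from suspensions and from Lie groups; see \cite{KMM} for recent work on the last kind. The general constructions of taut foliations are of a different nature. They cut, spin and blow up leaves, and they create holonomy that is trivial on one side only, which an analytic foliation cannot have.

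Two of these constructions concern us here. Thurston \cite{Thu86} showed that compact leaves of taut foliations are norm-minimizing, and Gabai \cite{Gab83} proved the converse. A nonempty closed oriented incompressible surface $S$ is \emph{algebraically fully marked} for a taut foliation $\F$ if $\langle e(\F),[S]\rangle=\pm\chi(S)$, where $e(\F)$ is the Euler class. Gabai and Yazdi \cite{GY} proved that in a hyperbolic manifold such a surface is homologous to a union of leaves of a taut foliation whose plane field is homotopic to that of $\F$. Together with \cite{Yaz}, this disproved Thurston's Euler class one conjecture. Their foliation is only transversely continuous, and they conjectured that the theorem is false in class $C^2$ \cite[Conjecture 8.1]{GY}.

We prove that both theorems hold in the analytic category. Throughout, 3-manifolds are closed, connected and oriented, and are given an analytic structure. Foliations have codimension one and are transversely oriented. Unless stated otherwise they are of class $C^{\infty,0}$, so that the leaves are smooth and the plane field is continuous.

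\begin{thm}\label{marked}
Let $S$ be an algebraically fully marked surface for a taut foliation $\F$ of a closed hyperbolic 3-manifold. Then there is a real-analytic taut foliation $\G$ such that
\begin{enumerate}
\item some union of leaves of $\G$ is homologous to $S$, and
\item $T\F$ and $T\G$ are homotopic as oriented plane fields.
\end{enumerate}
\end{thm}

\begin{cor}\label{euler}
Conjecture 8.1 of \cite{GY} is false. On a closed hyperbolic 3-manifold, a class of dual Thurston norm one is the Euler class of a taut foliation if and only if it is the Euler class of a real-analytic taut foliation.
\end{cor}

\begin{thm}\label{gabai}
Let $M$ be a closed hyperbolic 3-manifold. Every incompressible norm-minimizing surface representing a nonzero class in $H_2(M)$ is isotopic to a union of leaves of a real-analytic taut foliation. In particular $M$ has a real-analytic taut foliation if $b_1(M)>0$.
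\end{thm}

The $C^\infty$ version of Theorem \ref{gabai} is due to Gabai. To our knowledge, even the existence of an analytic foliation on all these manifolds was not known. Both theorems are consequences of our main result, which needs neither hyperbolicity nor homology.

\begin{thm}\label{main}
Let $\F$ be a foliation of a closed 3-manifold such that every minimal set contains a leaf with nonabelian fundamental group. Let $S$ be a finite, possibly empty, union of compact leaves. Then there is a real-analytic taut foliation $\G$ such that $T\G$ is homotopic to $T\F$ and $S$ is isotopic to a union of leaves of $\G$.
\end{thm}

\begin{cor}\label{ctwo}
Let $\F$ be a $C^2$ taut foliation of a closed hyperbolic 3-manifold. Then $T\F$ is homotopic to the plane field of a real-analytic taut foliation, except possibly when every leaf of $\F$ is a dense plane or a dense annulus.
\end{cor}

One cannot ask that $\G$ be homeomorphic to $\F$, since many smooth taut foliations admit no analytic structure; see \cite[Section 4]{Cal}.

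The proof of Theorem \ref{main} runs as follows. We first change $\F$ near its minimal sets until every leaf, apart from finitely many compact ones, passes through a trivially foliated region $\Sigma\times I$, where $\Sigma$ has genus four. Smoothing this foliation leaves small holes with nontrivial holonomy around them. We slide the holes along leaves into the regions $\Sigma\times I$. There two handles absorb their holonomy, and the other two are given the holonomies $t\mapsto t/2$ and $t\mapsto(t+1)/2$.

The main step is the passage from smooth to analytic, where local modifications are no longer available. We complexify the orbits of a transverse flow, and look for an integrable plane field that is holomorphic on a strip of width about $\eps$ around each orbit. The smooth foliation gives a solution up to an error smaller than any power of $\eps$. So it suffices to solve the linearized equation with a loss of $\eps^{-1}$. A holomorphic function on a strip is a superposition of simple poles lying outside the strip. Modulo the image of the linearized operator a pole can be carried along a leaf, and expanding holonomy carries it away from the strip. What remains is uniformly smooth. The obstruction to removing it is a holonomy-invariant quadratic differential, and the two affine maps leave none.

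Several ingredients have precedents. Filling holes by commutators comes from Thurston \cite{Thu76}; see also Meigniez \cite{Mei}. Propagation along leaves from the minimal sets is used for contact structures in \cite{ET,Bow,KR}, and our smoothing step uses flow box decompositions like those of Kazez and Roberts \cite{KR}. Unwanted holonomy is pushed to infinity along leaves in \cite{Li,GY}. Lemma \ref{genus} adapts arguments of Sacksteder \cite{Sac} and Plante \cite{Pla}. The analytic part uses Dyn'kin's pseudoanalytic extension \cite{Dyn}, and Lemma \ref{width} is an analogue of the convexity with corners of Diederich and Forn\ae ss \cite{DF}.

\subsection{Outline}
Section 2 collects background. In Section 3 we create the regions $\Sigma\times I$, and in Section 4 we use them to smooth the foliation. Section 5 solves the linearized equation. In Section 6 we construct the analytic foliation and prove the results stated above. Section 7 records a conjecture on the remaining case.

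\section{Background}

\subsection{Taut foliations}
A foliation is \emph{taut} if one closed transversal meets every leaf. A smooth foliation without torus leaves is taut \cite{Goo}. A smooth foliation is taut if and only if some closed 2-form is positive on its leaves \cite{Sul}. If there are no Reeb components, then the leaves are $\pi_1$-injective, and each leaf in the universal cover is closed and meets a transversal at most once \cite{Nov,Sol}.

\begin{thm}\label{known}
Let $M$ be a closed hyperbolic 3-manifold.
\begin{enumerate}
\item \textup{(Gabai \cite[Theorem 5.5]{Gab83})} An incompressible norm-minimizing surface representing a nonzero class is a union of leaves of a taut foliation.
\item \textup{(Gabai--Yazdi \cite[Theorem 1.1]{GY})} If $S$ is algebraically fully marked for a taut foliation $\F$, then $S$ is homologous to a union of leaves of a taut foliation whose plane field is homotopic to $T\F$.
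\end{enumerate}
\end{thm}

\subsection{Minimal sets}
The closure of each leaf contains a minimal set. A minimal set is a compact leaf, or all of $M$, or \emph{exceptional}, that is, transversely a Cantor set. The union of the compact leaves is closed \cite{Hae62}, and there are finitely many exceptional minimal sets \cite[Lemma 2.13]{Bow}. In a minimal set, every end of every leaf accumulates on the whole set.

\subsection{Horizontal foliations}
In Sections 3 and 4 we fix a smooth vector field $Z$ positively transverse to $\F$. A \emph{vertical} set is a union of orbit segments of $Z$. A topological foliation is \emph{horizontal} if it is locally given by the levels of a continuous function that strictly increases along $Z$. We call such a function a \emph{first integral}. General position in the leaves refers to the smooth structure of the local orbit spaces. A \emph{vertical homeomorphism} slides points along the orbits, preserving their order.

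A \emph{product} is an embedded $Y\times I$, with $Y$ a compact surface and $I$ a compact interval, such that each $Y\times\{t\}$ lies in a leaf and each $\{x\}\times I$ is an orbit segment. It has a top, a bottom and a side $\partial Y\times I$. It is a \emph{box} if $Y$ is a disk.

Let $\ell\times J$ be a vertical strip whose lines $\ell\times\{t\}$ lie in leaves, and let $f$ be an increasing homeomorphism of $J$. To \emph{shear} by $f$ is to cut along the strip and reglue by $f$. We realize this in a thin neighborhood $\ell\times[0,1]\times J$, by replacing the plaques with the graphs of $s\mapsto(1-s)t+sf(t)$. The result is again horizontal.

\subsection{Homeomorphisms of the interval}
We write $[a,b]=aba^{-1}b^{-1}$.

\begin{lem}\label{comm}\
\begin{enumerate}
\item Every increasing homeomorphism of a compact interval is a commutator of increasing homeomorphisms.
\item Every element of $\operatorname{Diff}_c^\infty(\R)$ is a product of two commutators in this group.
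\end{enumerate}
\end{lem}

\begin{proof}
Given $f$ as in (1), choose $g$ with $g(t)>t$ and $fg(t)>t$ at all interior points. Then $fg=kgk^{-1}$ for some $k$, so $f=[k,g]$. Part (2) is proved in \cite{BIP,Tsu}.
\end{proof}

\subsection{Analytic approximation}
We use the theorem of Grauert and Morrey \cite{Gra}: smooth maps from $M$ to an analytic manifold, and smooth sections of analytic vector bundles over $M$, are $C^\infty$ limits of analytic ones.

\section{Creating handles}

\begin{definition}
A \textbf{handle product} is a product $\Sigma\times I$, where $\Sigma$ is connected of genus four with one boundary component. Let $K$ be a finite union of compact leaves of a horizontal foliation $\F$. The pair $(\F,K)$ is \textbf{prepared} if
\begin{enumerate}
\item $\F$ is smooth near $K$, and each component of $K$ has nontrivial linear holonomy;
\item there are finitely many disjoint handle products in $M-K$ whose interiors meet every leaf in $M-K$.
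\end{enumerate}
\end{definition}

\begin{prop}\label{prepare}
Let $\F$ and $S$ be as in Theorem \ref{main}. Then there is a prepared pair $(\F',K)$ such that $S\subset K$ and every component of $K$ has genus at least two.
\end{prop}

The hypothesis implies that all compact leaves of $\F$ have genus at least two. In particular $\F$ has no Reeb components. We treat the minimal sets one at a time.

\subsection{Compact leaves}

\begin{lem}\label{collar}
Let $K$ be a compact leaf of genus $g\ge2$ that is not a limit of compact leaves on a given side. Let $0\ne\theta\in H^1(K;\Z)$. Then an arbitrarily thin collar on that side can be refoliated horizontally so that all leaves meeting it accumulate on $K$, and the germinal holonomy on that side is conjugate to $\gamma\cdot u=e^{\theta(\gamma)}u$.
\end{lem}

\begin{proof}
Parametrize a vertical arc on the given side by $(-\eta,0]$, and identify standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi_1K$ with their holonomies. For small $\eta$ they have no common fixed point in $(-\eta,0)$. We may assume that $a=a_1$ or $b=b_1$ has nontrivial germ. Inverting or interchanging $a$ and $b$ gives the first pair of another standard system. So we may assume that there are points $p<0$, arbitrarily close to $0$, with
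\[ p\le b(p)\le a(p),\qquad p<a(p). \]

The collar is obtained from $\Pi\times(-\eta,0]$, where $\Pi$ is a $4g$-gon, by gluing the sides using the generators. Suppose we are given new increasing maps on $(-\eta,\infty]$ that fix $\infty$, satisfy the surface relation, and agree with the old ones on $(-\eta,p]$. The same gluing then gives a new foliated collar, with $K$ at level $\infty$. If $p$ is close to $0$, the two collars agree near their far ends, and we identify them fiberwise. So it suffices to construct suitable maps.

First extend all generators by the identity on $[0,\infty]$. With $c=\prod_{i\ge2}[a_i,b_i]$ the relation reads $bab^{-1}=ca$. Put $q=b(p)$. The map $a$ has no fixed point in $[p,a(p)]$, an interval containing $q$. Also $ca(q)=ba(p)>q$. Hence we can choose $a'$ equal to $a$ on $(-\eta,q]$, with
\[ a'(t)>\max(t,c^{-1}(t))\ \text{ for }t\ge q,\qquad a'(t)=t+1\ \text{ for }t\ge1. \]
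Let $b'=b$ on $(-\eta,a(p)]$. The equation $b'a'=ca'b'$ holds for $t\le p$. It extends $b'$ uniquely to a homeomorphism fixing $\infty$, because $a'$ and $ca'$ move all points of $[p,\infty)$ and $[q,\infty)$, respectively, upward.

Next change $b'$ for large $t$ so that it is the identity near $\infty$. Then $[a',b']c$ has compact support in $(0,\infty)$, where the other generators are trivial. By Lemma \ref{comm}(1) we can restore the relation by changing $a_2,b_2$ on a compact subset of $(0,\infty)$.

Near $\infty$ the generators now act by integer translations, given by a nonzero class in $H^1(K;\Z)$. Let $f$ be a homeomorphism that passes, at some large height, from $t\mapsto t+1$ to the identity, or the reverse. Using $(f^m,f^n)$ for one pair $(a_i,b_i)$ switches the translations of that pair off or on, and keeps its commutator trivial. Since $g\ge2$, finitely many such switches lead to the class $-\theta$, with some other pair switched on during each of them. The coordinate $u=-e^{-t}$ gives the required germ. The new generators have no common fixed point in $(-\eta,\infty)$, so every orbit accumulates at $\infty$.
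\end{proof}

\subsection{The other minimal sets}
Let $\Lambda$ be a minimal set of the original foliation that is not a compact leaf, and let $L\subset\Lambda$ be a leaf with nonabelian fundamental group. If $L$ has positive genus, let $P\subset L$ be a one-holed torus. Otherwise let $P$ be a $\pi_1$-injective pair of pants. In both cases each component of $L-\Int P$ is noncompact and has connected boundary.

Say that $\Lambda$ \emph{has holonomy} if the holonomy of some loop in a leaf of $\Lambda$ moves points of $\Lambda$ arbitrarily close to its base point.

\begin{lem}\label{genus}
If $\Lambda$ does not have holonomy, then $L$ has infinite genus.
\end{lem}

\begin{proof}
There are disjoint parallel copies of $P$ at all nearby levels of $\Lambda$. By minimality and compactness, every point of $L$ is within bounded distance in $L$ of such a copy. This proves the lemma if $P$ is a one-holed torus. Otherwise $L$ is planar. The copies are $\pi_1$-injective in $M$, so each cuts $L$ into three unbounded pieces, and each piece contains another copy at bounded distance. Thus $L$ has exponential growth. We show that its growth is polynomial.

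Let $A$ and $I$ be compact vertical arcs, with $\Int I$ meeting $\Lambda$. Let $(A:I)$ be the supremum of the number of holonomy images of $I$ in $A$ with disjoint interiors. If it were infinite, a sequence of images would shrink to a point of $\Lambda$. By minimality some holonomy map $h$ would then send $I$ onto an arbitrarily short subarc of $\Int I$, and so would move a point of $\Lambda$. The iterates of that point would converge to a fixed point of $h$, and $\Lambda$ would have holonomy. So $(A:I)$ is finite.

Fix an arc $A_0$ whose interior meets $\Lambda$, and let $I_n$ shrink to a common interior point in $\Lambda$. Then $(A_0:I_n)\to\infty$. Let $\mu(A)$ be the limit of $(A:I_n)/(A_0:I_n)$ along a nonprincipal ultrafilter. This function is invariant under holonomy, is additive under subdivision, and vanishes on arcs missing $\Lambda$. By minimality it is finite, and positive on every arc whose interior meets $\Lambda$.

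Summing $\pm\mu$ over the vertical parts of piecewise vertical and leafwise loops defines a homomorphism $\pi_1M\to\R$. So on the maximal free abelian cover $\mu$ has a primitive, which is constant on leaves. A lift of $L$ therefore meets each box in at most two plaques. Since the cover has polynomial growth, so does $L$.
\end{proof}

\begin{lem}\label{rays}
Suppose that $\Lambda$ has holonomy. Then there is a simple closed curve $c$ in a leaf of $\Lambda$, disjoint from $P$, whose holonomy is a contraction on one side and which has the following property. Each component $C$ of $L-\Int P$ contains an embedded ray that starts on $\partial P$, misses $c$, and spirals onto $c$ from that side.
\end{lem}

\begin{proof}
Surface groups are generated by simple loops, so the holonomy of some simple loop moves a point of $\Lambda$ close to its base point. The forward or backward iterates of that point converge to a fixed point. This gives a simple closed curve $c_0$ whose holonomy is a contraction on a side, say the upper one, from which $\Lambda$ accumulates on $c_0$. Let $A$ be a thin vertical annulus above $c_0$, with $A-c_0$ disjoint from $P$. The leaves meet $A-c_0$ in spirals. Each $C$ accumulates on all of $\Lambda$, so it contains one of these spirals. If $c_0\not\subset L$, we take $c=c_0$.

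Suppose that $c_0\subset L$. Choose an embedded arc $\gamma\subset L$ from $c_0$ to a point $x\in\Int A$, with interior disjoint from $A$. Take a thin vertical strip $\gamma\times[0,\tau]$ above $\gamma$, meeting $A$ only at its ends and missing $P$ at positive levels. Let $I\subset A$ be its end above $x$. For small $\tau$, distinct points of $I$ lie on distinct spirals. Since $\Int I$ meets $\Lambda$, each $C$ contains a path from $\partial P$ to a point $y_C\in\Int I$. Fix these paths. They meet only finitely many spirals of $A$ and finitely many levels of the strip.

For large $n$, following the spirals for $n$ turns and then following the strip defines a map $g_n\colon I\to\Int I$. Let $x_n$ be its highest fixed point, and let $c$ be the corresponding closed curve. It is simple and misses $P$. As $n\to\infty$ we have $x_n\to x$ with $x_n\ne x$, and the level of $c$ in the strip tends to $0$. So for large $n$ the curve $c$ misses the fixed paths, and every $y_C$ lies above $x_n$. The $g_n$-trajectory of $y_C$ then spirals onto $c$ and misses $c\cup P$. Together with the path to $y_C$, it contains the required ray.
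\end{proof}

\begin{lem}\label{handle}
The foliation can be changed horizontally inside any neighborhood of $\Lambda$, so that this neighborhood contains a handle product with the following property. Every new leaf either meets the interior of the handle product, or is an old leaf that does not accumulate on $\Lambda$.
\end{lem}

\begin{proof}
\textbf{Case 1:} $\Lambda$ does not have holonomy. By Lemma \ref{genus}, $L$ contains a compact surface $Y$ of genus five with one boundary component. Two nearby parallel copies of $Y$ in $\Lambda$ bound a foliated interval bundle whose interior meets $\Lambda$. By Lemma \ref{comm}(1) we can refoliate this bundle, keeping the foliation of its boundary, so that only one handle has nontrivial holonomy. The other four give the handle product.

\textbf{Case 2:} $\Lambda$ has holonomy. Cut $P$ along two arcs into a disk $\Pi$. In a coordinate on the plaques near $\Pi$, with $\Pi$ at level $0$, crossing the arcs gives holonomy germs $a$ and $b$. Extend the arcs, using parallel copies of the rays of Lemma \ref{rays}, to disjoint lines $\ell_a,\ell_b\subset L$.

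Transport a small interval $J=[-\eta,\eta]$ along these lines. This is possible for all time because the ends spiral onto $c$. For small $\eta$ the resulting strips are embedded and disjoint, and they meet a thin neighborhood of $P$ only along the two arcs and their initial prolongations. Shearing along them gives a horizontal foliation. Indeed, near $c$ the shears amount to regluing along finitely many vertical annuli, by homeomorphisms that commute with the contraction. We can therefore replace $a$ and $b$ by arbitrary increasing maps $a',b'$ that agree with them outside $J$.

Consider the group generated by $t\mapsto t+1$ and $t\mapsto2t$. It acts freely on the orbit of an irrational $t_0\in(0,1)$, and we identify its Cayley graph with the graph of this orbit. The graph is not planar. To see this, contract the three edges $\{t_0+2k,t_0+2k+1\}$ with $k=0,1,2$, and the three lines
\[ 2t_0+\Z,\qquad t_0/2+\Z,\qquad (t_0+1)/2+\Z. \]
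The result contains $K_{3,3}$. Hence the corresponding infinite regular cover of $P$ has infinite genus. Choose in it a compact surface $\Sigma$ of genus four, with one boundary component, whose interior meets the sheet $t_0$. Choose $N\ge4$ so that all sheets meeting $\Sigma$ lie in $(-N,N)$.

Identify a tiny interval around $0\in J$ with $[-2N,2N]$. Choose $a',b'$ with no common fixed point in $\Int J$, and with $a'(t)=t+1$ and $b'(t)=2t$ on $[-N,N]$. Then $\Sigma$ embeds in a new leaf with trivial holonomy, and so it thickens to a handle product.

Every point of $\Int J$ can be moved by $a'^{\pm1}$ and $b'^{\pm1}$ into $[-N,N]$, since there is no common fixed point and monotone maps cannot jump over this interval. It can then be translated into $[0,1]$, and brought arbitrarily close to $t_0$ by the maps $t/2$ and $(t+1)/2$. A new leaf that reaches the interior of one of the strips can follow its side back to $\Pi\times\Int J$. So it meets the interior of the handle product. Any other leaf is an old leaf missing the open strips, and so does not accumulate on $\Lambda$.
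\end{proof}

\begin{proof}[Proof of Proposition \ref{prepare}]
Compact leaves close to a given compact leaf are graphs over it. By compactness, all compact leaves lie in a finite union of single leaves and vertical interval bundles bounded by compact leaves. After subdividing, the bundles have disjoint interiors, which miss $S$. Refoliate the interior of each bundle by noncompact leaves that spiral from one end to the other. Now there are finitely many compact leaves. Let $K$ be their union.

Apply Lemma \ref{collar} on both sides of each component of $K$, with the same primitive class $\theta$. After a vertical homeomorphism, the foliation near this component is given by $dz=z\theta$, where $\theta$ now denotes a smooth closed form. On each side, the leaves of a small collar are the fibers of the map $\log|z|-\int\theta$ to $\R/\Z$. They are copies of an end of the infinite cyclic cover, which has infinite genus. Take two far apart subsurfaces of genus four, and thicken them over two arcs whose interiors cover $\R/\Z$. This gives two disjoint handle products, and every leaf accumulating on that side meets the interior of one of them.

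The remaining minimal sets miss the bundles and the collars, so they are minimal sets of the original foliation. There are finitely many. Apply Lemma \ref{handle} in disjoint neighborhoods of them. Since the closure of every leaf contains a minimal set, the resulting pair is prepared.
\end{proof}

\section{Smoothing the foliation}

\begin{definition}
An \textbf{affine arc} for a smooth foliation is a transverse arc with a smooth coordinate $t\in(-1,2)$ in which $t\mapsto t/2$ and $t\mapsto(t+1)/2$ are holonomy maps. Let $\F$ be smooth and let $K$ be a finite union of compact leaves. The pair $(\F,K)$ is \textbf{flexible} if each component of $K$ has nontrivial linear holonomy, and every other leaf meets the subarc $(0,1)$ of some affine arc.
\end{definition}

\begin{prop}\label{smooth}
If $(\F,K)$ is prepared, then there is a flexible pair $(\F',K)$ with $\F'$ positively transverse to $Z$.
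\end{prop}

An \emph{approximation} near a compact set is a sequence of smooth foliations $\F_n$, defined for large $n$ on a fixed neighborhood of that set, with local first integrals $u_n$ such that $Zu_n>0$ and $u_n$ converges uniformly to a first integral of $\F$. Holonomy along compact paths then converges uniformly. We allow the neighborhood to be shrunk finitely many times.

We use the following extension principle. Let $u$ be a first integral on a box. Smooth functions $u_n\to u$ with $Zu_n>0$, given near a compact subset, extend to the box with the same properties. Indeed, one interpolates monotonically on vertical arcs, and patches with a partition of unity in the horizontal variables.

\begin{lem}\label{fill}
Let $H=D\times I$ be a box. Let $D_1,\dots,D_m$ be disjoint disks in $\Int D$, and let $J_1,\dots,J_m$ be open intervals with union $\Int I$. Every approximation near $\partial H$ extends to one near $H-\bigcup(\Int D_i\times J_i)$.
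\end{lem}

\begin{proof}
Choose smooth $v_n\to u$ on $H$ with $Zv_n>0$, which are first integrals of $\F_n$ near the top, the bottom and one vertical arc of the side. In the coordinate $v_n$ on this arc, let $f_n$ be the holonomy of $\F_n$ around the side. It is supported in a fixed compact subset of $\Int I$, and tends uniformly to the identity. By monotone interpolation we can write $f_n=f_{n,1}\cdots f_{n,m}$, where the diffeomorphism $f_{n,i}$ is supported in a fixed compact subset of $J_i$ and tends uniformly to the identity.

Join the $D_i$ to $\partial D$ by disjoint arcs $\gamma_i$, in the appropriate cyclic order. Shear the foliation defined by $v_n$ smoothly along $\gamma_i\times J_i$ by $f_{n,i}$. This gives an approximation near $H-\bigcup(\Int D_i\times J_i)$ with holonomy $f_n$ around the side. Near $\partial H$ it is conjugate to $\F_n$ by vertical diffeomorphisms, which tend to the identity and are trivial near the top and bottom. Cut them off with a function of the horizontal variables, and apply them.
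\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Every leaf in $M-K$ leaves a fixed collar of $K$. By compactness we may therefore shrink the handle products slightly, keeping the pair prepared. After a vertical homeomorphism, $\F$ is smooth near their union $X$.

\textbf{Step 1:} \emph{An approximation with holes.} Choose finitely many small disjoint closed plaques whose interiors meet every orbit segment of a fixed small length. From each point of their boundaries, follow the orbit in both directions to the interior of the next plaque. In general position the plaques and these vertical walls cut $M$ into small trivially foliated regions. After adding walls, the regions are boxes. Divide the walls by vertical edges into rectangles whose horizontal sides lie in the plaques.

Construct an approximation near the plaques, and then near the edges, by the extension principle. Consider a rectangle, with a first integral $u$ near it. Near its bottom, left side and top, $\F_n$ has first integrals converging to $u$. These prescribe a first integral along the right side only near its two ends, which are at different levels. So they extend along that side, and then over the rectangle.

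In this induction we take $\F_n=\F$ near a cell whenever $\F$ is smooth there and the earlier choices allow it. If the boxes are small, this covers all boxes meeting $K\cup X$. We obtain an approximation, equal to $\F$ near $K\cup X$, outside finitely many \emph{holes}. The holes are interiors of boxes disjoint from $K\cup X$.

\textbf{Step 2:} \emph{Moving the holes into $X$.} Every point of $M-(K\cup X)$ is joined, by an embedded arc in its leaf, to a point of $\partial\Sigma\times\Int I$ for some handle product. We can take the arc to be otherwise disjoint from $X$: since $\partial\Sigma$ is connected, it can go around any top or bottom that it meets. Prolong the arc slightly into $X$ and thicken it. This gives a box, which we call a \emph{ribbon}, that misses $K$ and the tops and bottoms of $X$.

For each hole, cover its closed central vertical arc by the initial ends of finitely many ribbons. By Lemma \ref{fill} we can replace the hole by thin holes, one for each ribbon. We trim each ribbon vertically so that it has the same height as its hole, and choose a final position for the hole at the end of the ribbon inside $X$.

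Put the vertical arcs at the centers of all initial and final positions in general position. In the base disk of a ribbon, the arcs belonging to the other holes project to finitely many points, distinct from the two belonging to its own hole. Join these two by a path avoiding the others. After narrowing the ribbons around these paths, and the holes accordingly, each ribbon misses the initial and final positions of all other holes.

Now treat the ribbons in turn. Discard the approximation inside a ribbon, and refill it by Lemma \ref{fill} with $m=1$, leaving a hole only at the final position. Ribbons may cross one another. This does no harm, since the lemma requires only an approximation near the boundary. After finitely many moves we have an approximation $\F_n$ near $M-\Int X$. It equals $\F$ near $K$ and near the tops and bottoms of $X$.

\textbf{Step 3:} \emph{Filling $X$.} Let $N$ be a small open collar of $K$ on which $\F_n=\F$. Each point of the compact set $M-(N\cup\Int X)$ is joined, in a leaf of $\F$ and outside $\Int X$, to a fixed vertical arc $\{x_0\}\times\Int I$ in the side of some handle product. By compactness and convergence, the same holds for $\F_n$ when $n$ is large, with all endpoints in compact subarcs $I'\subset\Int I$. Fix such an $n$.

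In each handle product the holonomy $f$ of $\F_n$ around the side lies in $\operatorname{Diff}_c^\infty(\Int I)$. By Lemma \ref{comm}(2), $f=[a_1,b_1][a_2,b_2]$. Identify $\Int I$ with $\R$ so that $I'\subset(0,1)$. Let $a_3,a_4$ be compactly supported diffeomorphisms equal to $t/2$ and $(t+1)/2$ on $[-1,2]$, and let $b_3=b_4=\mathrm{id}$. The suspension of this representation of $\pi_1\Sigma$ has boundary holonomy $f$, so it extends $\F_n$ smoothly over $\Sigma\times I$.

Every leaf in $M-K$ of the resulting foliation meets $M-(N\cup\Int X)$, and hence meets one of the arcs $I'$.
\end{proof}

\section{The linearized equation}

In this section $(\F,K)$ is a flexible pair, and $Z$ is an \emph{analytic} vector field positively transverse to $\F$, with flow $\varphi$.

\subsection{Integrability}
A \emph{chart} is a local diffeomorphism $D\times\R\to M$ of the form $(x,z)\mapsto\varphi_z(\iota(x))$, where $\iota$ is a smooth immersion of a compact surface $D$ transverse to $Z$. A change of chart has the form $(x,z)\mapsto(\tilde x(x),z+\tau(x))$. A prime denotes the $z$-derivative. A plane field transverse to $Z$ is given in a chart by $dz=A$, where $A=A_1dx_1+A_2dx_2$. It is integrable exactly when
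\[ \Omega(A):=d_xA+A\wedge A' \]
vanishes.

The surface $K$ is the transverse zero set of a section $\sigma$ of a flat real line bundle with structure group $\pm1$. After moving $\F$ by a $C^1$-small isotopy, we may take $\sigma$ analytic. If $K$ is empty, take $\sigma=1$. A \emph{$j$-form} will mean a section of $\Lambda^j(TM/\R Z)^*$, possibly twisted by this line bundle. For example, $A'$ and $\Omega(A)$ are forms, and so is the difference of two plane fields.

Let $\alpha$ be an analytic section of $T^*M$ with $\alpha(Z)=1$. The kernel of $\sigma'd\sigma+\sigma^2\alpha$ is an analytic plane field $A_*$, transverse to $Z$ and tangent to $K$. The smooth plane fields with these two properties are those of the form $A=A_*+\sigma B$. Put $\Phi(B)=\Omega(A)/\sigma$. Then
\begin{equation}\label{expand}
\Phi(B+b)=\Phi(B)+L_Bb+\sigma\,b\wedge b',\qquad L_Bb=d_xb+A\wedge b'+c\wedge b,
\end{equation}
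where
\[ c=c_*-\sigma B',\qquad c_*=(d_x\sigma+\sigma'A_*)/\sigma-A_*'. \]
The forms $c_*$ and $\Phi(0)$ are analytic, because their numerators vanish on $K$. With $\beta=\sigma b$ we also have
\begin{equation}\label{beta}
\sigma L_Bb=d_x\beta+A\wedge\beta'-A'\wedge\beta.
\end{equation}

Call a 2-form $\omega$ \emph{balanced} if $\sigma'\omega$ has integral zero over each component of $K$. In the chart $K\times\R$, both $A$ and $\beta$ vanish at $z=0$. So the $z$-derivatives at $z=0$ of $\Omega(A)$ and of \eqref{beta} are the exact forms $d_xA'$ and $d_x\beta'$. Thus $\Phi(B)$ and $L_Bb$ are balanced.

We will use forms that are only bounded and measurable in $x$. For them $d_x$ is taken in the sense of distributions, and suprema are essential suprema. The preceding computation remains valid.

Let $A_*+\sigma B_0$ be the plane field of $\F$, and write $L_0=L_{B_0}$.

\subsection{Approximate solutions on $M$}

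\begin{lem}\label{dense}
The image under $L_0$ of the smooth 1-forms is $C^\infty$-dense in the smooth balanced 2-forms.
\end{lem}

\begin{proof}
By the Hahn--Banach theorem it suffices to show that a distribution $\lambda$ annihilating the image annihilates all balanced forms.

In foliated coordinates $(x,u)$ on a box in $M-K$, formula \eqref{beta} says that $u'\sigma L_0b$ is the leafwise differential of $u'\sigma b$. Hence, for $\omega$ supported in the box, $\lambda(\omega)$ depends only on the vector field $(\int u'\sigma\omega)\,\partial_u$, where the integral is over plaques. So $\lambda$ defines a holonomy-invariant functional on compactly supported vector fields on transversals.

On an affine arc the holonomy contains all maps $t\mapsto(t+i)/2^n$ with $0\le i<2^n$. It therefore contains all germs of dyadic translations between points of $(0,1)$. So on $(0,1)$ the functional is a constant multiple of $f\partial_t\mapsto\int f\,dt$. The map $t\mapsto t/2$ divides this integral by four, so the constant is zero. Since every leaf in $M-K$ meets such an arc, $\lambda$ is supported on $K$. It therefore depends only on a finite jet along $K$.

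Near a component of $K$ we have $A=z\theta+O(z^2)$. Here $\theta$ is closed, and it is not exact because the linear holonomy is nontrivial. For a 1-form $\gamma$ on this component and $\beta=z^n\gamma$, the right side of \eqref{beta} is
\[ z^n\big(d\gamma+(n-1)\theta\wedge\gamma\big)+O(z^{n+1}). \]
For $n=1$ the bracket is an arbitrary 2-form of integral zero. For $n\ge2$ it is an arbitrary 2-form, since by Poincar\'e duality a nontrivial flat line bundle on a closed oriented surface has no second cohomology. So every balanced form agrees along $K$, to any finite order, with a form in the image.
\end{proof}

For a form on $M$ put $|f|_k=\sum_{j\le k}\sup|\partial_z^jf|$. We also consider complex-valued forms on $M\times\R$, with last coordinate $y$. A chart extends to $D\times\mathbb C$ by taking $y=\operatorname{Im}z$. We write $\partial,\dbar$ for the complex derivatives in $z$. A form is \emph{holomorphic} if $\dbar f=0$, and \emph{real} if $f(p,-y)=\overline{f(p,y)}$.

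Estimates are made in finitely many charts whose parts $|\operatorname{Re}z|<1$ cover $M$. In a chart, the components of bounded forms, and of $A$, grow at most exponentially in $|\operatorname{Re}z|$. This growth will always be dominated by a Gaussian factor.

\begin{lem}\label{low}
For each $k\ge1$ and $\eta>0$ there is a constant $C$ with the following property. If $\omega$ is a balanced 2-form on $M$ with $|\omega|_{k+2}\le1$, then there is a holomorphic 1-form $b$ on $M\times\R$ such that $|L_0b-\omega|_k\le\eta$, and $b$ and $d_xb$ are bounded by $C$ for $|z|\le3$ in the chosen charts.
\end{lem}

\begin{proof}
Write $\omega=\sum\omega_i$ using a fixed partition of unity subordinate to coordinate boxes. Let $\psi_\tau$ be a radial mollifier of radius $\tau$ in the $x$-plane. The Dirac mass minus $\psi_\tau$ is the divergence of a radial vector field, supported in $|x|\le\tau$ and of $L^1$ norm at most $\tau$. Convolving $\omega_i$ with this field gives a 1-form $b_i$ with
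\[ d_xb_i=\omega_i-\omega_i*\psi_\tau,\qquad |b_i|_{k+2}=O(\tau). \]
The operator $L_0-d_x$ involves one $z$-derivative and no $x$-derivative. Hence $\omega-L_0\sum b_i$ is within $O(\tau)$ of $\omega_\tau=\sum\omega_i*\psi_\tau$ in the norm $|\cdot|_{k+1}$. In particular the integrals of $\sigma'\omega_\tau$ over the components of $K$ are $O(\tau)$.

Fix a small $\tau$. As $\omega$ varies, the forms $\omega_\tau$ stay in a compact subset of the $|\cdot|_{k+1}$-closure of the smooth forms. By Lemma \ref{dense}, each is within $O(\tau)$ of the image under $L_0$ of one of finitely many smooth 1-forms. We obtain $\hat b$ with $|L_0\hat b-\omega|_{k+1}\le\eta/2$, and with $|\hat b|_{k+2}$ bounded independently of $\omega$. It follows that $d_x\hat b$ is bounded together with $k+1$ of its $z$-derivatives.

Let $b$ be the convolution of $\hat b$ in $z$ with a Gaussian of mass one and small fixed width. This operation is independent of the chart and commutes with $d_x$. It produces a form that is entire in $z$, with the stated bounds. As the width tends to zero, $|L_0(b-\hat b)|_k\to0$ uniformly in $\omega$.
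\end{proof}

\subsection{The complex domain}
The next lemma provides a transverse metric that holonomy expands, at every point, in some leafwise direction.

\begin{lem}\label{width}
There are finitely many charts with $D=[0,1]\times[-1,1]$, boxes $Q_i\subset D\times\R$ over $D$, and smooth functions $\rho_i>0$ on $Q_i$, such that
\begin{enumerate}
\item $(\partial_{x_1}+A_1\partial_z)\log\rho_i+A_1'>0$, where $A$ is the plane field of $\F$;
\item $\rho_i<1/2$ on $\partial Q_i$;
\item every point of $M$ is the image of a point of some $Q_i$ at which $\rho_i>1$.
\end{enumerate}
\end{lem}

\begin{proof}
From each $p\in M$ there are leafwise paths whose holonomy has arbitrarily large derivative. If $p\in K$, iterate a suitable loop. Otherwise go to the subarc $[0,1]$ of an affine arc, and repeatedly apply $2t$ or $2t-1$.

Take an immersed such path, with derivative greater than $8$ when measured by $Z$. Prolong it backward and thicken it to an immersion $\iota$ of $D$ into the leaf, so that the path is $x_1\mapsto\iota(x_1,0)$ for $x_1\in[1/2,1]$. Let $u$ be the first integral near $D\times\{0\}$ that equals $z$ over $(1/2,0)$. If the thickening is thin and $a$ is small, then $u'<1/8$ on the face $x_1=1$ of $Q=\{|u|\le a\}$.

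On $Q$ consider the function $u'g(x_1)\psi(x_2,u)$. Here $g>0$ has positive derivative, with $g(0)$ tiny, $g(1/2)=2$ and $g(1)=3$. Also $0<\psi\le1$, with $\psi(0,0)=1$ and $\psi$ tiny on the boundary of its domain. Since $(\partial_{x_1}+A_1\partial_z)u'=-A_1'u'$, the left side of (1) is the logarithmic derivative of $g$. Condition (2) holds, and the value at the point over $p$ is $2$. Now use the compactness of $M$.
\end{proof}

For $p\in M$ let $\rho(p)$ be the maximum of the $\rho_i$ over all points mapping to $p$. By (2) and (3), $\rho>1$ and $\rho$ is Lipschitz. For small $\eps>0$ put
\[ w=\rho|y|-\eps,\qquad U=\{w<0\}\subset M\times\R,\qquad \delta=-w/\eps. \]
For holomorphic forms on $U$ define
\[ \|f\|_r=\sum_{j\le r}\sup_U|\partial^jf|+\sup_U\delta^{1/2}|\partial^{r+1}f|. \]
From now on, constants do not depend on $\eps$.

Fix $y_0\le1$ such that $\sigma,A_*,c_*$ and $\Phi(0)$ extend holomorphically to a neighborhood of $V=M\times[-y_0,y_0]$. For a bounded form $f$ supported in $V$, put
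\[ Tf(x,z)=\int_{\mathbb C}k(z-\zeta)f(x,\zeta)\,d\!\operatorname{area}(\zeta),\qquad k(\xi)=\frac{e^{-\xi^2}}{\pi\xi}. \]
This is independent of the chart. We have $\dbar Tf=f$, and $T\dbar f=f$ if $f$ is Lipschitz in $z$. The operator $T$ is bounded in each $C^j$ norm on $V$.

By Borel's lemma, $B_0$ has a smooth real extension $\tilde B$, supported in $V$, such that $\dbar\tilde B$ vanishes to infinite order on $M$. Let $\chi$ be an even bump function equal to $1$ on $[-2,2]$, and put
\[ B^\eps=\tilde B-T\big(\chi(y/\eps)\,\dbar\tilde B\big). \]
Then for every $N$:
\begin{enumerate}
\item[(a)] $B^\eps-\tilde B=O(\eps^N)$ in $C^N(V)$;
\item[(b)] $B^\eps$ is real, and is holomorphic for $|y|\le2\eps$;
\item[(c)] each derivative of $\dbar B^\eps$ is $O(|y|^N)$, uniformly in $\eps$.
\end{enumerate}
For the rest of this section let $A=A_*+\sigma B^\eps$, $c=c_*-\sigma\partial B^\eps$ and $L=L_{B^\eps}$. The coefficients $A$ and $c$ also satisfy (b) and (c).

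\subsection{Moving the poles}

\begin{lem}\label{high}
There are $r\ge2$ and $C$ such that the following holds for small $\eps$. Every holomorphic 2-form $\omega$ on $U$ with $\|\omega\|_r\le1$ can be written as $Lb+\omega_1$, where $b$ and $\omega_1$ are holomorphic on $U$ and
\[ \|b\|_{r+1}\le C\eps^{-1},\qquad \sup_U|\partial^j\omega_1|\le C\quad(j\le r+3). \]
\end{lem}

\begin{proof}
For $t>0$ put
\[ m(t)=t^r\max\big(1,(\eps/t)^{1/2}\big),\qquad n(t)=t^r\min\big(1,(t/\eps)^{1/2}\big), \]
and let $m=n=0$ for $t\le0$. Both functions are nondecreasing. Moreover $m(t/2)\le2^{1-r}m(t)$ and $n(t)=m(t)\min(1,t/\eps)$.

\textbf{Step 1:} \emph{Extension.} For $\zeta=t+iy\notin U$ with $y>0$, put $\zeta^*=t+i\max(0,2\eps/\rho-y)$. Define $\zeta^*$ symmetrically for $y<0$. This map is uniformly Lipschitz, and
\[ |\zeta-\zeta^*|\le2w(\zeta),\qquad \delta(\zeta^*)=\min(1,w(\zeta)/\eps). \]
Extend $\omega$ outside $U$ by $\sum_{j\le r}\partial^j\omega(\zeta^*)(\zeta-\zeta^*)^j/j!$. The extension is Lipschitz in $\zeta$. Its $\dbar$-derivative telescopes to
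\[ \partial^{r+1}\omega(\zeta^*)\,(\zeta-\zeta^*)^r\,\dbar\zeta^*/r!. \]
Cut off the extension near $|y|=y_0$, and let $\mu$ be the $\dbar$-derivative of the result. Then
\[ \omega=T\mu\ \text{ on }U,\qquad |\mu|\le C_r\,m(w). \]

\textbf{Step 2:} \emph{Transport.} For 1-forms $\nu$ on $V$ define
\[ \tilde L\nu=d_x\nu+\partial(A\wedge\nu)+\dbar(\bar A\wedge\nu)+(c-\partial A)\wedge\nu. \]
This is independent of the chart. Indeed, under $z\mapsto z+\tau(x)$ the change $-d\tau\wedge(\partial+\dbar)\nu$ of the first term cancels the change of the next two.

We claim that there are $s>0$ and $C_0$, \emph{independent of $r$}, with the following property. If a 2-form $\mu$ is supported in $|y|\le s$ and $|\mu|\le m(w)$, then there is a 1-form $\nu$ supported in $\Int V$ with
\begin{equation}\label{push}
|\nu|\le C_0\,n(w),\qquad |\mu-\tilde L\nu|\le C_02^{-r}m(w).
\end{equation}

For each point of $M$ choose, measurably, a point of some $Q_i$ at which the maximum $\rho$ is attained. This writes $\mu$ as the sum of the pushforwards of forms $\mu_i\,dx_1\wedge dx_2$ on $Q_i\times[-s,s]$. They are supported where $\rho_i=\rho>1$, and $|\mu_i|\le Cm(w_i)$, where $w_i=\rho_i|y|-\eps$. Note that $w_i\le w$ everywhere. In the chart,
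\[ \tilde L(v\,dx_2)=\big(Yv+(c_1+\dbar\bar A_1)v\big)\,dx_1\wedge dx_2,\qquad Y=\partial_{x_1}+A_1\partial+\bar A_1\dbar. \]

The vector field $Y$ is real. For small $s$ and $\eps$, its trajectories starting in the support of $\mu_i$ stay close to plaques of $\F$. So they reach the face $x_1=1$ while remaining in $Q_i\times(-y_0/2,y_0/2)$, away from the other faces. Along them $Y\log|y|=\operatorname{Im}A_1/y$. By (a) and (b), $Y\log(\rho_i|y|)$ therefore differs by $O(s+\eps)$ from the expression in Lemma \ref{width}(1). Fix $s$ so small that, for some $\kappa>0$ and all small $\eps$,
\[ Yw_i\ge\kappa(w_i+\eps). \]

Solve $Yv+(c_1+\dbar\bar A_1)v=\mu_i$ along the trajectories, with zero initial value. The source vanishes until $w_i$ becomes positive, and the time elapsed since then is at most $\min(1,w_i/\kappa\eps)$. Since $m$ is nondecreasing, $|v|\le Cn(w_i)$.

Multiply $v$ by a cutoff function of $x_1$ that vanishes near $1$ and differs from $1$ only where $\rho_i<1/2$. There $w_i\le w/2$, so the error in the equation is at most $Cm(w/2)\le C2^{1-r}m(w)$. The charts have bounded multiplicity on the $Q_i$. Pushing forward and summing over $i$ proves \eqref{push}.

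Now fix $r\ge2$ with $C_02^{-r}\le1/2$. Apply the claim to the part of the form $\mu$ of Step 1 that lies in $|y|\le s$, then to the part of the error that lies there, and so on. The resulting series converge geometrically. We obtain
\[ \mu=\tilde L\nu+\mu_\infty, \]
where $|\nu|\le Cn(w)$, and $\mu_\infty$ is bounded and supported in $s\le|y|\le y_0$.

\textbf{Step 3:} \emph{The solution.} Put $b=T\nu$. It is holomorphic on $U$, since $\nu$ vanishes there. Let $z\in U$ and $\zeta\notin U$ lie over the same $x$, with $R=|z-\zeta|\le1$. Since $w$ is uniformly Lipschitz, $w(\zeta)+\eps\delta(z)\le CR$. Also $|k^{(j)}(z-\zeta)|\le CR^{-j-1}$. Hence
\[ |\partial^jb(z)|\le C+C\int_{\eps\delta(z)/C}^1R^{r-j}\min\big(1,(R/\eps)^{1/2}\big)\,dR. \]
This is $O(\log(1/\eps))$ for $j\le r+1$, and $O(\eps^{-1}\delta(z)^{-1/2})$ for $j=r+2$. So $\|b\|_{r+1}\le C\eps^{-1}$.

\textbf{Step 4:} \emph{The remainder.} On $U$ we have
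\[ \omega_1=\omega-Lb=T\mu_\infty-(LT\nu-T\tilde L\nu). \]
All $z$-derivatives of $T\mu_\infty$ are bounded on $U$ once $\eps<s/2$. For $z\in U$ the kernel $k(z-\zeta)$ is holomorphic near the support of $\nu$. Integration by parts therefore gives $LT\nu-T\tilde L\nu=\int E\wedge\nu$, where, with $\xi=z-\zeta$,
\[ E=\big(A(z)-A(\zeta)\big)k'(\xi)+\big(c(z)-c(\zeta)+\partial A(\zeta)\big)k(\xi). \]
For $f=A$ or $c$, write $f(z)-f(\zeta)=\partial f(\zeta)\xi+G_f\xi^2$. Then
\[ E=\partial A(\zeta)\,(\xi k)'+G_A\,\xi^2k'+\big(\partial c(\zeta)+G_c\xi\big)\,\xi k. \]
The functions $(\xi k)'$, $\xi^2k'$ and $\xi k$ are entire, with Gaussian decay on horizontal strips. Since $\nu$ is uniformly bounded, it remains to bound the $z$-derivatives of $G_f$.

By Taylor's formula, $G_f$ is $\int_0^1(1-t)\partial^2f(\zeta+t\xi)\,dt$ plus further terms. These are linear in $\dbar f$ and its first derivatives on the segment $[\zeta,z]$, with coefficients $\bar\xi/\xi^2$, $\bar\xi/\xi$ and $\bar\xi^2/\xi^2$. If $|\operatorname{Im}\zeta|\le2\eps$, they vanish by (b). Otherwise the segment lies in $|y|\le2|\xi|$. Then (c) shows that they are bounded as $\xi\to0$, together with all their derivatives and uniformly in $\eps$.
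\end{proof}

\begin{prop}\label{linear}
Let $r$ be as in Lemma \ref{high} and let $\eps$ be small. Every real, balanced, holomorphic 2-form $\omega$ on $U$ with $\|\omega\|_r<\infty$ equals $Lb$ for a real holomorphic $b$ with
\[ \|b\|_{r+1}\le C\eps^{-1}\|\omega\|_r. \]
\end{prop}

\begin{proof}
Let $\|\omega\|_r\le1$, and write $\omega=Lb+\omega_1$ by Lemma \ref{high}. The form $\omega_1$ is balanced. Apply Lemma \ref{low}, with $k=r+1$, to a fixed multiple of $\omega_1|_M$. This gives $b_1$ with $|L_0b_1-\omega_1|_{r+1}\le1/4$ and $\|b_1\|_{r+1}\le C$.

By (a), $|Lb_1-\omega_1|_{r+1}\le1/4+O(\eps)$ on $M$. The $z$-derivatives of $Lb_1-\omega_1$ up to order $r+2$ are uniformly bounded on $U$, and $U$ lies in $|y|<\eps$. So for small $\eps$,
\[ \|\omega-L(b+b_1)\|_r\le1/4+O(\eps)\le1/2. \]
The error is again balanced. Iterate and sum the geometric series. Finally replace the solution by its average with $\overline{b(p,-y)}$, which makes it real.
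\end{proof}

\section{Construction of the analytic foliation}

\subsection{From smooth to analytic}

\begin{thm}\label{analytic}
Let $(\F,K)$ be flexible, and let $Z$ be an analytic vector field positively transverse to $\F$. Then there is a real-analytic foliation $\G$ positively transverse to $Z$ such that $K$ is isotopic to a union of leaves of $\G$.
\end{thm}

\begin{proof}
We keep the notation of Section 5.

\textbf{Step 1:} \emph{Solving $\Phi=0$.} The form $\Phi(B^\eps)$ is holomorphic on $U$, and each of its derivatives is uniformly bounded. Since $\Phi(B_0)=0$, property (a) shows that its $z$-derivatives on $M$ are $O(\eps^N)$ for all $N$. By Taylor's formula, $\|\Phi(B^\eps)\|_r=O(\eps^3)$.

Put $b_0=0$ and $e_j=\Phi(B^\eps+b_j)$. Using Proposition \ref{linear}, choose $b_{j+1}$ with
\[ L(b_{j+1}-b_j)=-e_j,\qquad \|b_{j+1}-b_j\|_{r+1}\le C\eps^{-1}\|e_j\|_r. \]
By \eqref{expand}, $e_{j+1}=\sigma(b_{j+1}\wedge b_{j+1}'-b_j\wedge b_j')$. This form is balanced, and the Leibniz rule gives
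\[ \|e_{j+1}\|_r\le C\eps^{-1}\big(\|b_j\|_{r+1}+\|b_{j+1}\|_{r+1}\big)\|e_j\|_r. \]
For small $\eps$, induction gives $\|b_j\|_{r+1}=O(\eps^2)$ and $\|e_{j+1}\|_r\le\|e_j\|_r/2$. So the $b_j$ converge to a limit $b$. The plane field $A=A_*+\sigma(B^\eps+b)$ is real, bounded and holomorphic on $U$. It is tangent to $K$, and it satisfies $\Omega(A)=0$ in the sense of distributions.

\textbf{Step 2:} \emph{Integrating the plane field.} Work near a real point of a chart, over a small square centered at $x=0$. Let $A^n$ be mollifications of $A$ in $x$. Then $\Omega(A^n)$ is the difference between $A^n\wedge(A^n)'$ and the mollification of $A\wedge A'$. So $A^n-A$ and $\Omega(A^n)$ are bounded, and for almost every $x$ they tend to zero locally uniformly in $z$.

Let $h_n(x,t)$ be the solution of $dz=A^n$ along the path $(0,0)\to(x_1,0)\to(x_1,x_2)$, with initial value $t$ in a small complex disk. The defect $e=\partial_{x_1}h_n-A_1^n(x,h_n)$ vanishes at $x_2=0$, and satisfies
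\[ \partial_{x_2}e=(A_2^n)'e+\Omega(A^n)(\partial_{x_1},\partial_{x_2}). \]
So it is bounded and tends to zero in $L^1$. A subsequence of the $h_n$ converges to a function $h$ that is Lipschitz in $x$ and holomorphic in $t$, with $d_xh=A(x,h)$ almost everywhere. It is real for real $t$, and $\partial_th$ is close to $1$ if the square is small.

Inverting $h$ in $t$ gives a Lipschitz first integral $u$, holomorphic in $z$, with $Zu$ continuous and positive. If $\tilde u$ is another such first integral, then $\tilde u(x,h(x,t))$ is Lipschitz in $x$ with derivative zero almost everywhere. So it is locally an analytic function of $t$ alone. We obtain a finite open cover $\{O_i\}$ of $M$, with first integrals $u_i$ related locally by analytic diffeomorphisms $\gamma_{ij}$. The components of $K$ are leaves, since $A(x,0)=0$ in the chart $K\times\R$.

\textbf{Step 3:} \emph{Making the leaves analytic.} We use Haefliger's graph construction \cite{Hae71}. Glue small neighborhoods of the graphs of the $u_i$ in $O_i\times\R$ by the maps $(p,t)\mapsto(p,\gamma_{ij}(t))$. This gives an analytic 4-manifold $W$, an analytic submersion $\pi\colon W\to M$, and an analytic foliation of $W$ by the levels of $t$. The $u_i$ define a section $s$ of $\pi$, which is continuous together with its derivative along $Z$.

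By mollifying in flow coordinates, approximate $s$ and this derivative uniformly by a smooth section. Approximate that section in $C^1$ by an analytic map $f\colon M\to W$, and put $s_1=f\circ(\pi f)^{-1}$. This is an analytic section with $Z(t\circ s_1)>0$. So it pulls back the foliation of $W$ to an analytic foliation $\G$ positively transverse to $Z$.

Over a thin vertical collar of $K$, normalize the coordinates so that $u_i=0$ on $K$. The set $\{t\circ s_1=0\}$ is then well defined. If $s_1$ is close to $s$, it meets each fiber of the collar exactly once. It is a union of leaves isotopic to $K$.
\end{proof}

\subsection{Foliations with a compact leaf}

\begin{lem}\label{nonabelian}
Let $\F$ be a taut foliation with a compact leaf $S$ on a closed hyperbolic 3-manifold. Then every minimal set of $\F$ contains a leaf with nonabelian fundamental group.
\end{lem}

\begin{proof}
Compact leaves have genus at least two, and $M$ is not a minimal set. Suppose that $\Lambda$ is an exceptional minimal set whose leaves are all planes and annuli. Consider the path-metric completion of the component of $M-\Lambda$ containing $S$. By Dippolito's octopus decomposition \cite[Section 5.2]{CC}, it is the union of a compact connected manifold $N$ and finitely many vertical interval bundles over noncompact subsurfaces of its boundary leaves. Enlarge $N$ so that $S\subset\Int N$ and these subsurfaces are annular neighborhoods of ends. No leaf of $\Lambda$ is isolated on both sides, so $N$ embeds in $M$.

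Each component of $\partial N$ is a union of disks and annuli. It is either a sphere, or a torus containing the core of an annular leaf, which is essential in $M$. Since $M$ is irreducible and atoroidal, it bounds a ball or a solid torus. This ball or solid torus cannot contain $S$, so it misses $\Int N$. Thus these balls and solid tori are the components of $M-\Int N$, and the connected set $\Lambda$ lies in one of them, say $H$.

Let $\tilde H$ be a component of the preimage of $H$ in the universal cover, and let $\lambda\subset\tilde H$ be a lifted leaf. The boundary of $\tilde H$ is connected, so its complement is connected. Since $\lambda$ separates, one side of $\lambda$ lies in $\tilde H$. A closed transversal through all leaves lifts to a line that crosses $\lambda$ exactly once, and this line meets lifts of $S$ on both sides of $\lambda$. So $S$ meets $H$, a contradiction.
\end{proof}

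\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{prepare} and \ref{smooth} give a flexible pair $(\F_1,K)$ with $S\subset K$. The foliations $\F$ and $\F_1$ are positively transverse to a common vector field, so their plane fields are homotopic.

A leaf in $M-K$ meets the subarc $[0,1]$ of an affine arc infinitely often, so it is noncompact. Hence $\F_1$ has no torus leaf, and some closed 2-form on $M$ is positive on it. Write this form as a harmonic form for an analytic metric plus an exact form, and approximate the primitive of the latter. This makes the closed form analytic. Its kernel is spanned by an analytic vector field $Z$ positively transverse to $\F_1$.

Apply Theorem \ref{analytic} with this $Z$. The resulting foliation $\G$ is taut, because the same closed form is positive on it. Its plane field is homotopic to $T\F_1$, and $S$ is isotopic to a union of its leaves.
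\end{proof}

\begin{proof}[Proof of Theorems \ref{marked} and \ref{gabai}]
Theorem \ref{known} gives a taut foliation with all the required properties except analyticity. It has a compact leaf. By Lemma \ref{nonabelian}, Theorem \ref{main} applies to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{euler}]
The conjecture asserts that for some $C^2$ taut foliation and some fully marked surface, no $C^2$ taut foliation satisfies (1) and (2) of Theorem \ref{marked}. So it is false. If $e(\F)$ has dual norm one, then it attains its norm on an integral class, because the Thurston norm ball is a rational polytope \cite{Thu86}. An incompressible norm-minimizing representative of that class is algebraically fully marked, and Theorem \ref{marked} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ctwo}]
Compact leaves have genus at least two. By Duminy's theorem \cite{CaCo}, the semiproper leaves of an exceptional minimal set of a $C^2$ foliation have infinitely many ends, so their fundamental groups are nonabelian. The hypothesis of Theorem \ref{main} can therefore fail only if $M$ is itself minimal and all leaves are planes or annuli. In all other cases the theorem applies, after an isotopy that makes the leaves smooth and changes the plane field arbitrarily little \cite[Section 2]{KR}.
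\end{proof}

\section{A conjecture}

The hypothesis on fundamental groups is used only to create handles, and our construction gives nothing when all leaves of a minimal set are planes and annuli. On hyperbolic manifolds we expect that this case does not separate $C^2$ from analytic foliations.

\begin{conj}
The plane field of every $C^2$ taut foliation of a closed hyperbolic 3-manifold is homotopic to that of a real-analytic taut foliation.
\end{conj}

By Corollary \ref{ctwo}, only minimal foliations by planes and annuli remain to be considered.

\end{document}
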